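\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corolletter}[thmletter]{Corollary}

\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\pf}[1]{\smallskip\emph{#1:}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\inn}{\operatorname{Inn}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

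\begin{document}

\title[$\out(G)$ for one-relator groups with torsion]{The outer automorphism groups of one-relator groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F28, 20F05, secondary 20E36, 20F65}

\keywords{One-relator groups, Outer automorphism groups, Nielsen equivalence}


\begin{abstract}
We determine the outer automorphism group of a one-relator group with torsion $G=F/\ncl{R^n}$ on any finite number of generators. If $G$ is one-ended then $\out(G)$ is the stabiliser in $\out(F)$ of the conjugacy class of $R$ up to inversion, and we list the finite groups which arise in each rank. The main step extends a 1977 theorem of Pride from rank two to all ranks: unless $R$ is primitive, $G$ has a single Nielsen class of generating tuples of minimal size.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is the free group with basis $x_1,\ldots,x_k$, where $k\geq2$, and $R\in F$ is a non-trivial cyclically reduced word which is not a proper power. For $n>1$ we write $N=\ncl{R^n}$ for the normal closure of $R^n$. The group
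\[
G=F/N=\langle x_1,\ldots,x_k;R^n\rangle
\]
is a \emph{one-relator group with torsion}. It is one-ended precisely when $R$ lies in no proper free factor of $F$. The word $R$ is \emph{primitive} if it belongs to a basis of $F$.

Logan classified the groups $\out(G)$ for $k=2$ \cite{Logan}. In this paper we remove the restriction on the number of generators.

\p{The inducing homomorphism}
Let $\aut(F;R)$ consist of the automorphisms of $F$ which send $R$ to a conjugate of $R^{\pm1}$, and let $\out(F;R)$ be its image in $\out(F)$. Let $\out^+(F;R)$ be the subgroup, of index at most two, which fixes the conjugacy class of $R$. Elements of $\aut(F;R)$ preserve $N$, so there is an \emph{inducing homomorphism}
\[
\theta:\out(F;R)\longrightarrow\out(G).
\]
Its domain does not involve $n$, and a presentation for it can be computed by the algorithms of Whitehead and McCool \cite{McCool}. To understand $\out(G)$ we must therefore find the image and the kernel of $\theta$. When $k=2$ the image is given by a theorem of Pride \cite{Pride}, and the kernel is controlled by Nielsen's isomorphism $\out(F)\cong\GL_2(\Z)$. Neither tool applies when $k>2$.

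\p{Main theorem}
We write $C_m$ for the cyclic group of order $m$ and $D_m$ for the dihedral group of order $2m$, so $D_1=C_2$ and $D_2=C_2\times C_2$. Let $\mathcal{O}_k$ be the finite set of orders of torsion elements of $\out(F)$.

\begin{thmletter}\label{thm:main}
Let $G=\langle x_1,\ldots,x_k;R^n\rangle$ with $k\geq 2$ and $n>1$.
\begin{enumerate}
\item Suppose that $G$ is one-ended.
\begin{enumerate}
\item\label{main:iso} The map $\theta:\out(F;R)\to\out(G)$ is an isomorphism. In particular, $\out(G)$ embeds into $\out(F)$ and is independent of $n$.
\item\label{main:finite} Every finite subgroup of $\out(G)$, and so $\out(G)$ itself if it is finite, is isomorphic to $C_m$ or $D_m$ with $m\in\mathcal{O}_k$.
\end{enumerate}
\item\label{main:ends} Suppose that $G$ is not one-ended. Choose the basis so that the smallest free factor containing $R$ is $\langle x_1,\ldots,x_j\rangle$, $j<k$, and let $\tau$ be the automorphism $x_k\mapsto x_kR^n$ fixing the other generators.
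\begin{enumerate}
\item If $R$ is not primitive then $\theta$ induces $\out(F;R)/\ncl{\tau}\cong\out(G)$.
\item If $R$ is primitive then $\out(G)\cong\big(\out^+(F;R)/\ncl{\tau}\big)\rtimes\aut(C_n)$.
\end{enumerate}
\end{enumerate}
Moreover, for every $k$ and $n$, each group listed in (\ref{main:finite}) is isomorphic to $\out(G)$ for some $R$ with $G$ one-ended.
\end{thmletter}

For $k=2$ we have $\mathcal{O}_2=\{1,2,3,4,6\}$, and we recover the nine finite groups of \cite{Logan}. The last case of the theorem becomes Logan's $D_n\rtimes\aut(C_n)$. For $k>2$ the infinite groups in (\ref{main:iso}) include the extended mapping class groups of once-punctured surfaces. We identify the infinite groups exactly, as subgroups of $\out(F)$, but we do not give a list of their isomorphism types such as exists for $k=2$.

The surjectivity of $\theta$ comes from the following theorem.

\begin{thmletter}\label{thm:nielsen}
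Let $G=\langle x_1,\ldots,x_k;R^n\rangle$ with $n>1$ and $R$ not primitive. Then every generating $k$-tuple of $G$ is the image of a basis of $F$. Equivalently, $G$ has exactly one Nielsen equivalence class of generating $k$-tuples.
\end{thmletter}

The hypothesis on $R$ is needed: if $R$ is primitive and $k=2$ then there is in general more than one class \cite{Pride}. Theorem~\ref{thm:nielsen} has the following consequence, which reduces the isomorphism problem for these groups to Whitehead's algorithm.

\begin{corolletter}\label{cor:iso}
Let $F_i/\ncl{R_i^{n_i}}$, $i=1,2$, be one-relator groups with torsion as above. They are isomorphic if and only if $n_1=n_2$ and some isomorphism $F_1\to F_2$ sends $R_1$ to $R_2^{\pm1}$.
\end{corolletter}

Our second application is to the full automorphism group. We write $\gamma_g$ for conjugation by $g$.

\begin{corolletter}\label{cor:aut}
If $G$ is one-ended then $\aut(G)\cong\aut(F;R)/\{\gamma_g: g\in N\}$. Finite presentations of $\aut(G)$ and $\out(G)$ can be computed from $R$ and $n$.
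\end{corolletter}

\p{Previous results}
For $k=2$, Theorem~\ref{thm:nielsen} and Corollary~\ref{cor:iso} are due to Pride \cite{Pride}, and Theorem~\ref{thm:main} is due to Logan \cite{Logan}. Gardam--Kielak--Logan have since related the rank two case to JSJ decompositions and to the torsion-free quotient $F/\ncl{R}$ \cite{GKL}.

For $k>2$, the earlier results known to us either restrict the relator or are less precise. Uniqueness of the Nielsen class in one-ended one-relator groups is a conjecture going back to Magnus, and Kapovich--Schupp proved it for generic relators \cite{KS}; see \cite{Kap26} for recent work on generic presentations. Shpilrain computed the kernel of $\aut(F;R)\to\aut(G)$ under a strong small cancellation condition \cite{Shp}. Combining this with work of Rosenberger, he obtained the isomorphism of Corollary~\ref{cor:aut} when $R$ is a surface relator. As $G$ is hyperbolic, Levitt's work describes a finite-index subgroup of $\out(G)$ when $G$ is one-ended \cite{Levitt}, and Dahmani--Guirardel's algorithms decide isomorphism and find generators for $\out(G)$ \cite{DG}. These general results do not relate $\out(G)$ to $\out(F)$.

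The condition $n>1$ cannot be dropped. For $n=1$ there can be infinitely many Nielsen classes, and Corollary~\ref{cor:iso} fails \cite{Brunner}. Ionin--Semidetnov recently showed that it fails even for groups with negative immersions \cite{IS}. The kernel of $\theta$ is infinite for the fundamental group of a closed orientable surface of genus at least two, by the Birman exact sequence.

\p{Overview of the paper}
Section~\ref{sec:background} collects the classical results that we use. In Section~\ref{sec:nielsen} we prove Theorem~\ref{thm:nielsen}. We fold a graph which carries the generating tuple and some relator cycles, as in \cite{KS} and \cite{LW}, and we stop when two relator cycles first collide. An inequality of Louder--Wilton \cite{LW} then lets us discard a cycle, except in one configuration with $n=2$, which we treat using units in a group algebra. In Section~\ref{sec:embedding} we prove that $\theta$ is injective when $G$ is one-ended, and in Section~\ref{sec:ends} we treat the remaining groups. In Section~\ref{sec:finite} we determine the finite groups which occur. We assemble the proof of Theorem~\ref{thm:main} in Section~\ref{sec:assemble}, and prove the two corollaries in Section~\ref{sec:applications}.

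\section{One-relator groups and free groups}\label{sec:background}

In this section we state the background results and record two short lemmas. We write $\overline{G}=F/\ncl{R}$, and $C$ for the subgroup of $G$ generated by $R$. For a group $H$, we write $H'$ for its derived subgroup. General references are \cite[Sections~I.4, II.5 and~IV.5]{LS}.

\begin{proposition}\label{prop:classical}
The following hold.
\begin{enumerate}
\item\label{c:magnus} (Magnus) Two elements of a free group with the same normal closure are conjugate up to inversion.
\item\label{c:rank} (Magnus, Whitehead) If $E$ is free of rank $j$, $r\in E$, and $E/\ncl{r}$ can be generated by $j-1$ elements, then $r$ is primitive.
\item\label{c:weinbaum} (Weinbaum \cite{Weinbaum}) No proper non-empty subword of $R$ is trivial in $\overline{G}$.
\item\label{c:order} (Brodski\u{\i} \cite{Brodskii}, Burns--Hale \cite{BH}) $\overline{G}$ has a right-invariant total order.
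\item\label{c:lewin} (Lewin--Lewin \cite{Lewin}) The group algebra of $\overline{G}$ over any field embeds in a skew field.
\item\label{c:lyndon} (Karrass--Magnus--Solitar, Lyndon) The group $C$ has order $n$, and every torsion element of $G$ is conjugate into $C$. There is an isomorphism of $\Z G$-modules $N/N'\cong\Z[G/C]$ taking $gR^ng^{-1}$ to $gC$.
\item\label{c:newman} (Newman \cite{Newman}) A non-empty reduced word which is trivial in $G$ contains a subword of length greater than $(n-1)|R|$ of a cyclic permutation of $R^{\pm n}$.
\item\label{c:ends} (Fischer--Karrass--Solitar \cite{FKS}, Shenitzer \cite{Shenitzer}) $G$ is one-ended if and only if $R$ lies in no proper free factor of $F$.
\end{enumerate}
\end{proposition}

The \emph{Whitehead graph} of a cyclically reduced word has vertices $x_i^{\pm1}$, and an edge joining $y^{-1}$ to $z$ for each two-letter subword $yz$ of the cyclic word. Call it \emph{$2$-connected} if it is connected and has no cut vertex.

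\begin{proposition}[Whitehead \cite{Whitehead}, see also \cite{StallingsW}]\label{prop:whitehead}
The Whitehead graph of a cyclically reduced primitive word is not $2$-connected. If $R$ lies in no proper free factor and has minimal length in its $\aut(F)$-orbit, then its Whitehead graph is $2$-connected.
\end{proposition}

The next two lemmas are well known.

\begin{lemma}\label{lem:malnormal}
The subgroup $C$ is malnormal in $G$, and $G$ has trivial centre.
\end{lemma}

\begin{proof}
The Cayley graph of $G$ gives an exact sequence
\begin{equation}\label{eq:resolution}
0\to\Z[G/C]\to(\Z G)^k\to\Z G\to\Z\to0.
\end{equation}
For $1\neq L\leq C$, dimension shifting in Tate cohomology gives $\widehat{H}^0(L;\Z[G/C])\cong\widehat{H}^{-2}(L;\Z)\cong L$. Each coset fixed by $L$ contributes a summand $\Z/|L|$ to the left-hand side, so $L$ fixes only one coset. This is malnormality. A central element thus lies in every conjugate of $C$, and is trivial because $G\neq C$.
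\end{proof}

Let $\|g\|$ denote the cyclically reduced length of $g\in F$.

\begin{lemma}\label{lem:short}
Let $\phi\in\aut(F)$ satisfy $\|\phi(x_i)\|=1$ and $\|\phi(x_ix_j)\|=2$ for all $i<j$. Then, up to an inner automorphism, $\phi$ permutes the letters $x_i^{\pm1}$.
\end{lemma}

\begin{proof}
If the axes of $\phi(x_i)$ and $\phi(x_j)$ in the Cayley tree were disjoint then $\|\phi(x_ix_j)\|>2$. So the axes meet pairwise, and hence have a common vertex. After conjugating this vertex to the identity, each $\phi(x_i)$ has length one.
\end{proof}

\section{Nielsen equivalence of generating tuples}\label{sec:nielsen}

In this section we prove Theorem~\ref{thm:nielsen}, so we assume that $R$ is not primitive. We fix a right-invariant order on $\overline{G}$.

\subsection{Graphs and $R$-cycles}
A \emph{labelled graph} is a finite directed graph whose edges are labelled by the $x_i$. Morphisms preserve directions and labels, and $o(e)$ and $t(e)$ denote the origin and terminus of an edge $e$. Let $\Omega$ be the rose with $k$ petals. A connected labelled graph $\Gamma$ with a base vertex has a homomorphism $f:\pi_1\Gamma\to F$ given by reading labels, and $\rk\Gamma$ denotes the rank of $\pi_1\Gamma$. We call $\Gamma$ \emph{full} if $\pi_1\Gamma\to\overline{G}$ is onto. By Proposition~\ref{prop:classical}(\ref{c:rank}), a full graph has rank at least $k$.

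A \emph{fold} identifies two edges which have the same label and a common origin or a common terminus. Folds are $\pi_1$-surjective. Every morphism factors as a sequence of folds followed by an immersion, and a $\pi_1$-surjective immersion of connected graphs is injective \cite{Stallings}.

Let $S_d$ be the circle spelling $R^d$, and let $S=S_1$, so that $S_d$ covers $S$. For a vertex $s$ of $S$, let $p_s\in\overline{G}$ be the prefix of $R$ ending at $s$. The $p_s$ are distinct by Proposition~\ref{prop:classical}(\ref{c:weinbaum}), and an edge $e$ of $S$ labelled $x$ satisfies $p_{t(e)}=p_{o(e)}x$.

An \emph{$R$-cycle of degree $d$} in $\Gamma$ is a morphism $S_d\to\Gamma$. We view a finite family of $R$-cycles as a morphism $P\to\Gamma$, where $P$ is a disjoint union of circles covering $S$.
\begin{itemize}
\item A \emph{collision} is a pair of distinct vertices of $P$ with the same image in $\Gamma$ and the same image in $S$.
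\item The family is \emph{reduced} if no two distinct edges of $P$ have the same image in $\Gamma$ and the same image in $S$.
\item An edge of $\Gamma$ is \emph{free} if it has exactly one preimage in $P$.
\end{itemize}

The following lemma is a special case of the dependence theorem of Louder--Wilton \cite{LW}. We include a version of their proof, since we need the statement in exactly this form.

\begin{lemma}[Louder--Wilton]\label{lem:LW}
Let $\Gamma$ be full, and let $P\to\Gamma$ be a non-empty reduced family of $R$-cycles, of total degree $d$, with no free edge. Then $\rk\Gamma\geq k+d-1$.
\end{lemma}

\begin{proof}
We may assume $d\geq2$. Let $Z_0$ be the bipartite graph whose nodes are the vertices of $\Gamma$ and the vertices of $S$, and in which each vertex of $P$ gives an arc joining its two images. Define $Z_1$ in the same way using edges. There are maps $o,t:Z_1\to Z_0$. Let $W$ be the labelled graph whose vertices are the components of $Z_0$ and whose edges are the components of $Z_1$. It is a quotient of $\Gamma$, so it is full and $\rk W\geq k$. Since $\chi(S)=\chi(P)=0$ we have $\chi(Z_0)-\chi(Z_1)=\chi(\Gamma)$, and hence
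\[
\rk\Gamma-\rk W=b_1(Z_0)-b_1(Z_1).
\]
We show that the right-hand side is at least $d-1$.

Order the vertices $s$ of $S$ by the elements $p_s$. Order the edges of $S$ so that edges with the same label are in the same order as their origins. By right-invariance they are also in the same order as their termini. Build $Z_i$ by starting with the nodes coming from $\Gamma$, and adding the nodes $s$ coming from $S$ in increasing order, each with its $d$ arcs. Let $a(s)$ be the increase in $b_1$ when $s$ is added. Then $a(s)$ is $d$ minus the number of previously built components which these arcs reach.

Let $e$ be an edge of $S$. The map $o$ sends the arcs at $e$ bijectively to the arcs at $o(e)$. It also sends the part of $Z_1$ which has the same label as $e$ and was built before $e$ into the part of $Z_0$ built before $o(e)$. Hence $a(e)\leq a(o(e))$, and likewise $a(e)\leq a(t(e))$. Going once round the circle $S$, we obtain
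\[
b_1(Z_0)-b_1(Z_1)=\sum_{\text{vertices }s}a(s)-\sum_{\text{edges }e}a(e)\geq\max_e a(e)-\min_e a(e).
\]
As the family is reduced, $Z_1$ has no multiple arcs, so the least edge $e$ has $a(e)=0$. It remains to find an edge with $a(e)=d-1$, and for this we may reverse both orders if we wish.

As there is no free edge, $Z_1$ has no node of valence one. Take an end block $B$ of a component of $Z_1$ which is not a point. Then $B$ is $2$-connected, contains at least two nodes coming from $S$, and contains at most one cut vertex of $Z_1$. After possibly reversing the orders, the greatest edge $e$ of $S$ appearing in $B$ is not a cut vertex of $Z_1$. All its neighbours then lie in $B\setminus\{e\}$, which is connected and was built before $e$. Thus $a(e)=d-1$.
\end{proof}

Suppose that the cycle $c$ of a family crosses a free edge $e$. To \emph{collapse} $c$ is to delete $e$ from $\Gamma$ and $c$ from the family. The graph $\Gamma\setminus e$ is connected and
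\begin{equation}\label{eq:collapse}
\pi_1\Gamma=\pi_1(\Gamma\setminus e)\ast\langle qcq^{-1}\rangle,
\end{equation}
where $c$ may be read from any of its vertices and $q$ is any path in $\Gamma\setminus e$ from the base vertex to that vertex. In particular, collapsing preserves fullness.

\begin{lemma}\label{lem:collapse}
Let $\Gamma$ be full, with a reduced family of $m$ $R$-cycles, each of degree at least two. Then $\rk\Gamma\geq k+m$. If equality holds, then the cycles can be collapsed one after another until either none remains, or a single cycle remains which has degree two and no free edge.
\end{lemma}

\begin{proof}
Collapse for as long as possible, and suppose that $l$ cycles remain, of total degree $d\geq2l$. The resulting graph is full and has rank $\rk\Gamma-m+l$. If $l=0$ this is at least $k$. If $l>0$ then Lemma~\ref{lem:LW} gives $\rk\Gamma\geq k+m+(d-l-1)$. Here $d-l-1\geq0$, with equality only if $l=1$ and $d=2$.
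\end{proof}

\subsection{Cycles of degree two}
We now deal with the second outcome of Lemma~\ref{lem:collapse}.

\begin{lemma}\label{lem:two}
Let $n=2$, and let $\Gamma$ be a connected labelled graph of rank $k+1$ such that $\pi_1\Gamma\to G$ is onto. Let $c:S_2\to\Gamma$ have no free edge, and suppose that $c$ represents a primitive conjugacy class of $\pi_1\Gamma$. Then $\pi_1\Gamma=B\ast\langle r\rangle$, where $r$ is conjugate to $c$ and $f(B)=f(\pi_1\Gamma)$.
\end{lemma}

\begin{proof}
Choose a basis of $\pi_1\Gamma$ containing a conjugate of $c$. Represent it by a morphism $\Delta_0\to\Gamma$, where $\Delta_0$ is a wedge of $k$ circles together with a copy of $S_2$ joined to the base vertex by an arc. Factor this morphism into folds $\Delta_0\to\Delta_1\to\cdots\to\Delta_l$ and an immersion. All these maps are isomorphisms on $\pi_1$, so $\Delta_l$ embeds in $\Gamma$. Each $\Delta_j$ carries a cycle of degree two, which we still call $c$.

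Let $Y_0(\Delta_j)$ be the graph whose nodes are the vertices of $\Delta_j$, and in which each vertex $s$ of $S$ gives an arc joining the images of the two lifts of $s$ to $S_2$. Define $Y_1(\Delta_j)$ in the same way using edges. Loops of $Y_0$ are collisions, and nodes of valence one in $Y_1$ are free edges. On each component of $Y_1$, the maps $o,t:Y_1\to Y_0$ are injective on arcs. So if $Y_1$ contains a circuit then so does $Y_0$.

The graph $Y_0(\Delta_0)$ is a forest. The graph $Y_0(\Delta_l)$ is not, because $Y_1(\Delta_l)$ has no node of valence one. Let $j$ be least such that $Y_0(\Delta_j)$ is not a forest, and put $\Delta=\Delta_j$. As $Y_0(\Delta)$ is obtained from a forest by identifying two nodes, it contains exactly one circuit $\kappa$. Suppose that the two edges of $\Delta_{j-1}$ being folded have a common origin; the other case is symmetric. Then $o$ defines a map $Y_1(\Delta)\to Y_0(\Delta_{j-1})$, again injective on the arcs of each component. Hence $Y_1(\Delta)$ is a forest, and $c$ has a free edge $e$ in $\Delta$.

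We claim that $\kappa$ is a loop. Let $W$ be the labelled graph whose vertices and edges are the components of $Y_0(\Delta)$ and $Y_1(\Delta)$. It is a quotient of $\Delta$ with $|R|-1$ fewer vertices and $|R|$ fewer edges, so $\rk W=k$.

Let $\Lambda=\mathbb{F}_2\overline{G}$. For a labelled graph $\Theta$, let $\mathcal{C}(\Theta)$ be the chain complex over $\mathbb{F}_2$ of the $\overline{G}$-cover of $\Theta$ defined by the labels, and write $H_*(\Theta)$ for its homology. It consists of the free left $\Lambda$-modules on the edges and on the vertices of $\Theta$, with $\partial e'=x\,t(e')+o(e')$ for an edge $e'$ labelled $x$.

The group $H_1(\Omega)$ is the first homology modulo two of $\ncl{R}$. Since $f(\pi_1\Delta)N=F$, we have $(f(\pi_1\Delta)\cap\ncl{R})N=\ncl{R}$. As $N$ is generated by squares of elements of $\ncl{R}$, the map $H_1(\Delta)\to H_1(\Omega)$ is onto. Therefore $H_1(W)\to H_1(\Omega)$ is onto. The graphs $\Delta$, $W$ and $\Omega$ are full, so each has $H_0=\mathbb{F}_2$, and it follows that the map of homology groups relative to base vertices, $H_1(W,*)\to H_1(\Omega,*)$, is onto. Both of these modules are free of rank $k$, so this map is injective by Proposition~\ref{prop:classical}(\ref{c:lewin}). Hence $H_1(W)\to H_1(\Omega)$ is an isomorphism, and $H_1(\Delta)\to H_1(W)$ is onto.

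Consider the chain map $\mathcal{C}(S)\to\mathcal{C}(\Delta)$ which sends a cell to the sum of the images of its two lifts, and let $\mathcal{D}$ be its image. In degree $i$ it is the boundary map of $Y_i(\Delta)$, tensored with $\Lambda$. So its cokernel is $\mathcal{C}(W)$, and its kernel is generated by the element $\sum_{s\in\kappa}s$ of degree zero. The exact sequence
\[
H_1(\Delta)\to H_1(W)\to H_0(\mathcal{D})\to H_0(\Delta)\xrightarrow{\ \cong\ }H_0(W)
\]
shows that $H_0(\mathcal{D})=0$. On the other hand, $s\mapsto p_s^{-1}$ defines a surjection $H_0(S)\to\Lambda$, and hence a surjection $H_0(\mathcal{D})\to\Lambda/\Lambda u$, where $u=\sum_{s\in\kappa}p_s^{-1}$. Thus $vu=1$ for some $v\in\Lambda$. In a right-ordered group, the greatest and the least of the products of an element of the support of $v$ with an element of the support of $u$ each arise in only one way. So these two products coincide, and $u$ has a single element in its support. The $p_s$ are distinct, so $\kappa$ has a single arc. This proves the claim.

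The collision $\kappa$ cuts $c$ into two closed paths, both reading the same cyclic permutation of $R$. One of them avoids the free edge $e$. Put $B=\pi_1(\Delta\setminus e)$, and let $r=qcq^{-1}$ as in (\ref{eq:collapse}), with $c$ read from the collision. Then $f(r)$ is the square of an element of $f(B)$, and the lemma follows.
\end{proof}

\subsection{Removing relator cycles}
We now combine Lemmas~\ref{lem:collapse} and~\ref{lem:two}.

\begin{proof}[Proof of Theorem~\ref{thm:nielsen}]
Let $g_1,\ldots,g_k$ generate $G$. Any lifts $y_1,\ldots,y_k\in F$ of the $g_i$, together with finitely many conjugates of $R^n$, generate $F$. Choose the lifts and the conjugates so that the number $m$ of conjugates is least. If $m=0$ then the $y_i$ form a basis, as required. We suppose that $m>0$ and obtain a contradiction.

Take a wedge of $k$ circles spelling the $y_i$. Attach $m$ disjoint copies of $S_n$ to the base vertex, by arcs spelling (possibly unreduced) words for the conjugating elements. This graph has rank $k+m$, carries a family $P$ of $m$ $R$-cycles with no collision, and folds onto $\Omega$. In $\Omega$ the family has a collision, because $n>1$. Let $\Gamma$ be the first graph in the folding sequence in which a collision occurs.

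The family is reduced in $\Gamma$. Indeed, suppose that two edges of $P$ have the same images in $\Gamma$ and in $S$. Their images in the preceding graph are either equal or are the pair being folded, so share an origin or a terminus. The corresponding endpoints in $P$ then form a collision in the preceding graph, which is impossible.

We have $f(\pi_1\Gamma)=F$ and $\rk\Gamma\leq k+m$, so equality holds in Lemma~\ref{lem:collapse}. Number the cycles $c_1,\ldots,c_m$ in the order in which they collapse, with the uncollapsed cycle last if there is one. Let $\Gamma^i$ be the graph obtained after $i$ collapses, and let $H_i=f(\pi_1\Gamma^i)$. By (\ref{eq:collapse}), $H_{i-1}$ is generated by $H_i$ and one conjugate of $R^n$.

The group $Q=\pi_1\Gamma/\ncl{c_1,\ldots,c_m}$ is generated by $k$ elements which map to $g_1,\ldots,g_k$. So if $B\leq\pi_1\Gamma$ maps isomorphically onto $Q$, then $f(B)$ is generated by lifts of the $g_i$. The minimality of $m$ gives:
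\begin{equation}\label{eq:minimal}
\text{$f(B)$ together with $m-1$ conjugates of $R^n$ cannot generate $F$.}
\end{equation}

Suppose first that $c_m$ is not collapsed, so that $n=2$. Then $\Gamma^{m-1}$ has rank $k+1$ and $\pi_1\Gamma^{m-1}/\ncl{c_m}\cong Q$. Hence $\pi_1\Gamma^{m-1}$ maps onto $G$, and $c_m$ is primitive by Proposition~\ref{prop:classical}(\ref{c:rank}). Lemma~\ref{lem:two} provides a subgroup $B$ which maps isomorphically onto $Q$ and has $f(B)=H_{m-1}$. This contradicts (\ref{eq:minimal}).

Therefore all the cycles collapse. Taking $B=\pi_1\Gamma^m$ in (\ref{eq:minimal}) shows that $H_{i-1}\neq H_i$ for every $i$. Now consider a collision in $\Gamma$. There are two cases.

\pf{The two vertices lie on $c_i$ and $c_j$, with $i<j$} Read from the collision, $c_i$ and $c_j$ are loops at the same vertex with the same label. Since $c_j$ lies in $\Gamma^i$, (\ref{eq:collapse}) gives $H_{i-1}=H_i$, a contradiction.

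\pf{Both vertices lie on $c_i$} The collision cuts $c_i$ into two $R$-cycles. One of these, $c'$ say, avoids the free edge used to collapse $c_i$, and so lies in $\Gamma^i$. If $c'$ has degree one then the label of $c_i$, read from the collision, is the $n$th power of the label of $c'$. So again $H_{i-1}=H_i$. If $c'$ has degree at least two then $c',c_{i+1},\ldots,c_m$ is a reduced family of $m-i+1$ cycles, each of degree at least two, in the full graph $\Gamma^i$. This graph has rank $k+m-i$, which contradicts Lemma~\ref{lem:collapse}.
\end{proof}

\begin{corollary}\label{cor:onto}
If $R$ is not primitive then $\aut(F;R)\to\aut(G)$ is onto.
\end{corollary}

\begin{proof}
Let $\psi\in\aut(G)$. By Theorem~\ref{thm:nielsen}, the tuple $(\psi(x_i))_i$ lifts to a basis of $F$, so $\psi$ is induced by some $\phi\in\aut(F)$. As $\psi$ is injective, $\phi(N)=N$. Proposition~\ref{prop:classical}(\ref{c:magnus}) and the uniqueness of roots in $F$ show that $\phi\in\aut(F;R)$.
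\end{proof}

\section{$\out(G)$ embeds into $\out(F)$}\label{sec:embedding}

In this section we prove the following theorem.

\begin{theorem}\label{thm:inject}
Suppose that $G$ is one-ended. If $\phi\in\aut(F)$ induces the identity on $G$, then $\phi=\gamma_g$ for some $g\in N$.
\end{theorem}

The proof has two steps. The first is cohomological, and uses the fact that $H^0(G;KG)=H^1(G;KG)=0$ for $K=\Z$ or $\Q$ when $G$ is one-ended.

\begin{lemma}\label{lem:metabelian}
Under the hypotheses of Theorem~\ref{thm:inject}, there exists $\nu\in N$ such that $\phi$ and $\gamma_\nu$ induce the same automorphism of $F/N'$.
\end{lemma}

\begin{proof}
Write $M=N/N'=\Z[G/C]$. As $\phi(N)=N$, we have $\phi(R)=hR^{\epsilon}h^{-1}$ for some $h\in F$ and $\epsilon=\pm1$. The image of $h$ in $G$ normalises $C$, so it lies in $C$ by Lemma~\ref{lem:malnormal}. Since $\phi$ is the identity on $G$, it acts on $M$ as a $\Z G$-module map, and it multiplies the generator $C$ by $\epsilon$. Hence it acts on $M$ as multiplication by $\epsilon$. The formula
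\[
\delta(g)=\phi(g)g^{-1}N'
\]
defines a derivation $\delta:F\to M$, and $\delta$ restricts to $N$ as $\epsilon-1$ times the quotient map.

Suppose that $\epsilon=-1$. The module map $(\Z G)^k\to M$ which sends the $i$th basis element to $\delta(x_i)$ restricts to multiplication by $-2$ on the submodule $M$ of (\ref{eq:resolution}). So $M\otimes\Q$ is a direct summand of $(\Q G)^k$, and the augmentation ideal $I$ of $\Q G$ is finitely generated and projective. The vanishing of $H^0(G;\Q G)$ and $H^1(G;\Q G)$ says that restriction $\Hom(\Q G,\Q G)\to\Hom(I,\Q G)$ is an isomorphism. Finitely generated projective modules are reflexive, so the inclusion $I\to\Q G$ is an isomorphism. This is absurd.

Thus $\epsilon=1$, and $\delta$ descends to a derivation of $G$. Identify $M$ with the submodule $\{\mu\in\Z G:\mu R=\mu\}$ via $gC\mapsto g(1+R+\cdots+R^{n-1})$. As $H^1(G;\Z G)=0$, there exists $\mu\in\Z G$ with $\delta(g)=(1-g)\mu$ for all $g$. Then $(1-g)(\mu R-\mu)=0$ for all $g$, so $\mu R=\mu$ because $G$ is infinite. Let $\nu\in N$ represent $\mu$. Then $\delta(g)=\nu g\nu^{-1}g^{-1}N'$, as required.
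\end{proof}

The second step uses Whitehead graphs to show that primitive words contain no long piece of the relator. This idea appears in \cite{Shp}, where it is credited to Turner.

\begin{proof}[Proof of Theorem~\ref{thm:inject}]
By Lemma~\ref{lem:metabelian} we may assume that $\phi$ is the identity on $F/N'$. Change basis so that $R$ has minimal length in its $\aut(F)$-orbit. Its Whitehead graph is then $2$-connected.

Let $U$ be a cyclically reduced primitive word. Suppose that a power of $U$ contains a subword of length greater than $|R|$ of a power of $R^{\pm1}$. Then every two-letter subword of the cyclic word $R$ or $R^{-1}$ occurs in the cyclic word $U$, so the Whitehead graph of $U$ is $2$-connected. This contradicts Proposition~\ref{prop:whitehead}. By Proposition~\ref{prop:classical}(\ref{c:newman}), therefore, every bi-infinite path reading $\cdots UUU\cdots$ in the Cayley graph of $G$ is an embedded line. In particular, $U$ has infinite order in $G$.

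Write $\phi(U)=hVh^{-1}$ with $V$ cyclically reduced. The word $V$ is also primitive. For $g\in F$, let $[g]$ be the $1$-chain of the path in the Cayley graph of $G$ which starts at the identity and reads $g$. Since $\phi(U)U^{-1}\in N'$, we have $[U]=[\phi(U)]$. As $hVh^{-1}=U$ in $G$, this reads
\[
[U]=[h]+h[V]-U[h].
\]
Summing the translates of this equation by all powers of $U$ gives an equality of locally finite chains
\[
\sum_{j\in\Z}U^j[U]=\sum_{j\in\Z}hV^j[V].
\]
Each side is an embedded oriented line, so the two lines are the same. The element $U$ translates this line by $|U|$ edges and also by $|V|$ edges. Hence $V$ is a cyclic permutation of $U$.

Thus $\phi$ fixes the conjugacy classes of the $x_i$ and the $x_ix_j$. By Lemma~\ref{lem:short}, $\phi=\gamma_g$ for some $g\in F$. The image of $g$ in $G$ is central, so $g\in N$ by Lemma~\ref{lem:malnormal}.
\end{proof}

\section{The groups with more than one end}\label{sec:ends}

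In this section we prove part (\ref{main:ends}) of Theorem~\ref{thm:main}. Let $A=\langle x_1,\ldots,x_j\rangle$ be the smallest free factor containing $R$, and let $B=\langle x_{j+1},\ldots,x_k\rangle\neq1$. Let $N_0$ be the normal closure of $R^n$ in $A$, and put $G_0=A/N_0$. Then $G=G_0\ast B$. The group $G_0$ is $C_n$ if $R$ is primitive, and is one-ended otherwise.

For $H=A$ or $G_0$, let $\A(H)$ be the group of automorphisms of $H\ast B$ which fix $H$ pointwise. The group $\A(G_0)$ is generated by $\aut(B)$ and the maps $x_k\mapsto x_kh$ with $h\in G_0$ \cite{FR}. So the natural homomorphism $\pi:\A(A)\to\A(G_0)$ is onto.

\begin{lemma}\label{lem:kernel}
The kernel $K$ of $\pi$ is the normal closure of $\tau$ in $\A(A)$.
\end{lemma}

\begin{proof}
We use the spine $\X(H)$ of the outer space of $H\ast B$ relative to $H$, which is contractible \cite{GL1,GL2}. Its vertices are the minimal simplicial $(H\ast B)$-trees, without redundant vertices, whose edge stabilisers are trivial and whose non-trivial vertex stabilisers are exactly the conjugates of $H$. Its simplices are chains of equivariant collapses.

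The \emph{type} of a simplex is the quotient graph of its largest tree, based at the image of the vertex fixed by $H$, together with the chain of forests being collapsed. The possible types do not depend on $H$. A tree with quotient graph $\Delta$ identifies $H\ast B$ with $H\ast\pi_1\Delta$, so $\A(H)$ is transitive on the simplices of each type. The stabiliser of a simplex is an extension
\[
1\to H^v\to\stab\to\aut(\text{type})\to1,
\]
where $v$ is the valence of the base vertex, and $H^v$ consists of the twists by elements of $H$ on the $v$ half-edges at this vertex.

Taking the quotient of a tree by $N$ gives a $\pi$-equivariant, type-preserving map $\X(A)\to\X(G_0)$. The homomorphism $\pi$ is onto, and it maps each simplex stabiliser onto the corresponding one with kernel $N_0^v$. Hence $\X(A)/K\cong\X(G_0)$. As $\X(A)$ is connected and $\X(G_0)$ is simply connected, $K$ is generated by its simplex stabilisers \cite{Armstrong}.

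An element of such a stabiliser $N_0^v$ has the form $t_i\mapsto u_it_iu_i'$ with $u_i,u_i'\in N_0$, where $(t_i)$ is a basis of a complementary free factor to $A$. It is therefore a product of maps which multiply a single $t_i$, on the left or the right, by some $aR^{\pm n}a^{-1}$ with $a\in A$. Each of these is conjugate in $\A(A)$ to $\tau^{\pm1}$. Since $\tau\in K$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:ends}
If $R$ is not primitive then the kernel of $\theta$ is $\ncl{\tau}$. If $R$ is primitive then $\out(G)\cong\big(\out^+(F;R)/\ncl{\tau}\big)\rtimes\aut(C_n)$.
\end{proposition}

\begin{proof}
Suppose that $R$ is not primitive, and let $\phi\in\aut(F;R)$ induce an inner automorphism of $G$. We modify $\phi$ by inner automorphisms three times. First, $\phi(A)$ is the smallest free factor containing $\phi(R)$, so we may assume that $\phi(A)=A$. Then $\phi$ induces conjugation by an element which normalises the free factor $G_0$, and so lies in $G_0$. We may therefore also assume that $\phi$ induces the identity on $G$. Finally, by Theorem~\ref{thm:inject} applied to $G_0$, we may assume that $\phi$ is the identity on $A$. Now $\phi\in K$, and Lemma~\ref{lem:kernel} applies.

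Suppose that $R$ is primitive, so that $A=\langle R\rangle$ and $G_0=C$. Every automorphism of $G$ sends $C$ to a conjugate. The automorphisms preserving $C$ form the group $\A(C)\rtimes\aut(C)$, which meets $\inn(G)$ in $\langle\gamma_R\rangle\leq\A(C)$. Hence $\out(G)\cong(\A(C)/\langle\gamma_R\rangle)\rtimes\aut(C)$. Similarly $\out^+(F;R)\cong\A(A)/\langle\gamma_R\rangle$, and the result follows from Lemma~\ref{lem:kernel}.
\end{proof}

\section{The possibilities for $\out(G)$ when it is finite}\label{sec:finite}

In this section we find the finite groups of the form $\out(F;R)$. We identify $F$ with $\inn(F)$, so that $\alpha g\alpha^{-1}=\alpha(g)$ for $\alpha\in\aut(F)$ and $g\in F$. We write $\widehat{\alpha}$ for the image of $\alpha$ in $\out(F)$. The group $\out(F;g)$ is defined for every $g\neq1$, and is unchanged if $g$ is replaced by a root or a conjugate.

\subsection{Finite subgroups}
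We begin with the restriction, which is an easy consequence of the theorem of Dyer--Scott that the fixed subgroup of a finite order automorphism of $F$ is a free factor \cite{DS}.

\begin{lemma}\label{lem:dihedral}
Suppose that $R$ lies in no proper free factor. Then every finite subgroup $Q$ of $\out(F;R)$ is cyclic, or is generated by the images of two involutions of $\aut(F)$.
\end{lemma}

\begin{proof}
Let $E=\{\phi\in\aut(F):\widehat{\phi}\in Q,\ \phi(R)=R^{\pm1}\}$, and let $E^+\leq E$ be the subgroup fixing $R$. The group $E$ maps onto $Q$ with kernel $\langle R\rangle$. By Dyer--Scott $E^+$ is torsion-free. It is virtually cyclic, so $E^+=\langle\delta\rangle\cong\Z$. If $E=E^+$ then $Q$ is cyclic. Otherwise, an element $\beta\in E\setminus E^+$ inverts $R$ and hence inverts $\delta$. It both fixes and inverts $\beta^2\in E^+$, so $\beta^2=1$. Then $E$ is generated by the involutions $\beta$ and $\delta\beta$.
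\end{proof}

\subsection{Realising the possibilities}
We now prove a converse, using geodesic currents \cite{KapCurrents}. Each $g\neq1$ has a counting current $\eta_g$, which records the number of occurrences of each reduced word in the cyclic words $g^{\pm1}$. Currents converge when these counts do. The group $\out(F)$ acts linearly and continuously on currents, with $\widehat{\phi}\eta_g=\eta_{\phi(g)}$. The currents of elements which are not proper powers, and are pairwise non-conjugate up to inversion, are linearly independent.

Suppose that $u_1,\ldots,u_l,c\in F$, and that no two consecutive terms of the sequence $u_1,\ldots,u_l,cu_1c^{-1}$ commute. Axes of non-commuting elements have bounded overlap, so only a bounded amount of cancellation occurs between the factors of $g_j=u_1^j\cdots u_l^jc$, read cyclically. Therefore
\begin{equation}\label{eq:limit}
\tfrac1j\eta_{g_j}\longrightarrow\eta_{u_1}+\cdots+\eta_{u_l}\qquad(j\to\infty).
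\end{equation}

Let $\overline{cv}$ be the closure of unprojectivised outer space. Kapovich--Lustig constructed a continuous pairing $\langle T,\mu\rangle\geq0$ of trees $T\in\overline{cv}$ with currents $\mu$, homogeneous in $T$ and linear in $\mu$, such that $\langle T,\eta_g\rangle$ is the translation length of $g$ in $T$ \cite{KL1}. A current is \emph{filling} if it pairs positively with every $T\in\overline{cv}$. Let $\mathcal{V}$ be the set of words $x_i$ and $x_ix_j$, $i<j$, and let $\lambda(T)$ be the sum of their translation lengths in $T$. Then $\lambda>0$ on $\overline{cv}$ by Serre's lemma, and $\{\lambda=1\}$ is compact \cite{CM}. In particular, the filling currents form an open set. The next lemma is a form of Kapovich--Lustig's proper discontinuity argument \cite{KL2}.

\begin{lemma}\label{lem:currents}
Suppose that $\frac1j\eta_{g_j}$ converges to a filling current $\mu$. Then, for all large $j$, the current $\eta_{g_j}$ is filling and $\out(F;g_j)\leq\stab(\mu)$.
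\end{lemma}

\begin{proof}
The first assertion holds by openness. If the second fails then, along a subsequence, there are elements $\widehat{\phi}_j\in\out(F;g_j)\setminus\stab(\mu)$. An element occurring infinitely often would fix $\mu$ by continuity, so we may assume that they are distinct. Let $T_j$ be the Cayley tree with the action twisted by $\phi_j$. Then $\lambda(T_j)\to\infty$, as only finitely many outer automorphisms keep the cyclic lengths of the words of $\mathcal{V}$ below a given bound. Passing to a subsequence, $T_j/\lambda(T_j)$ converges to some $T\in\overline{cv}$. Since $\|g_j\|/j$ is bounded,
\[
\langle T,\mu\rangle=\lim\frac{\|\phi_j(g_j)\|}{j\,\lambda(T_j)}=\lim\frac{\|g_j\|}{j\,\lambda(T_j)}=0.
\]
This contradicts the assumption that $\mu$ is filling.
\end{proof}

\begin{proposition}\label{prop:realise}
Let $Q\leq\out(F)$ be a finite subgroup which is cyclic, or is generated by the images of two involutions of $\aut(F)$. Then $Q=\out(F;R)$ for some $R$ lying in no proper free factor.
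\end{proposition}

\begin{proof}
It is enough to find $g\neq1$ with $\out(F;g)=Q$, and then to let $R$ be a cyclically reduced conjugate of its root. Indeed, if $R$ lay in a proper free factor then multiplying a complementary generator by $R$ would give an element of infinite order in $\out(F;R)$.

\pf{The trivial group} List the words of $\mathcal{V}$ and the word $v=x_1^2x_2x_1x_2^2$ as $v_1,\ldots,v_l$. The current $\mu=\sum_i i\,\eta_{v_i}$ is filling, and an element of $\stab(\mu)$ preserves the conjugacy class of each $v_i$ up to inversion. By Lemma~\ref{lem:short} it is represented by a map $x_i\mapsto x_i^{\epsilon_i}$, and the words $x_ix_j$ force the signs $\epsilon_i$ to be equal. Inverting all the generators does not send $v$ to a conjugate of $v^{\pm1}$. So $\stab(\mu)=1$. Applying (\ref{eq:limit}) and Lemma~\ref{lem:currents} with $u_i=v_i^i$ and $c=1$, and taking a root, we obtain an element $u$, not a proper power, such that $\eta_u$ is filling and $\out(F;u)=1$.

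We use this element $u$ in the remaining cases. Note that $\phi(u)$ and $\psi(u)$ are not conjugate up to inversion when $\widehat{\phi}\neq\widehat{\psi}$, and in particular they do not commute.

\pf{The cyclic case} Let $Q=\langle\widehat{\alpha}\rangle$ have order $m\geq2$. Then $\alpha^m\in F$, and we put
\[
g_j=(u^j\alpha)^m=u^j\,\alpha(u)^j\cdots\alpha^{m-1}(u)^j\,\alpha^m\in F.
\]
The automorphism $u^j\alpha$ fixes $g_j$, so $Q\leq\out(F;g_j)$.

\pf{The dihedral case} Let $Q=\langle\widehat{\alpha},\widehat{\beta}\rangle$, where $\alpha$ and $\beta$ are involutions. Let $\delta=\alpha\beta$, let $m$ be the order of $\widehat{\delta}$, and put
\[
g_j=(u^j\alpha u^{-j}\beta)^m=\Big(\prod_{i=0}^{m-1}\delta^i(u)^j\,\delta^i\alpha(u)^{-j}\Big)\,\delta^m\in F.
\]
The involutions $u^j\alpha u^{-j}$ and $\beta$ both invert $g_j$, so $Q\leq\out(F;g_j)$.

\smallskip
In both cases (\ref{eq:limit}) applies, because $\widehat{\alpha}$ and $\widehat{\beta}$ are non-trivial. The limit $\mu$ is a sum of currents $q\eta_u$ with $q\in Q$, and it includes $\eta_u$, so it is filling. An element of $\stab(\mu)$ sends $\eta_u$ to some $q\eta_u$, and so equals $q$. By Lemma~\ref{lem:currents}, $\out(F;g_j)=Q$ for all large $j$.
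\end{proof}

It remains to show that the required dihedral subgroups exist.

\begin{lemma}\label{lem:reflections}
If $m\in\mathcal{O}_k$ then there are two involutions of $\aut(F)$ whose images in $\out(F)$ generate a copy of $D_m$.
\end{lemma}

\begin{proof}
For $m\leq2$, use the automorphisms which invert a single generator. Let $m\geq3$. By the realisation theorem \cite{Culler}, $L=\Z/m$ acts faithfully on a finite connected graph $\Delta$ of rank $k$. After subdividing and then collapsing invariant forests, we may assume that the action has no inversions and no invariant forest containing an edge.

As $L$ is abelian, each vertex $v$ and edge $e$ of $\Delta/L$ has a well-defined stabiliser $L_v$ or $L_e$. If $e$ is not a loop then $L_e$ is a proper subgroup of both $L_{o(e)}$ and $L_{t(e)}$, since otherwise the preimage of $e$ is a forest. Lift a maximal tree $T$ of $\Delta/L$. The vertices of $\Delta$ are then the pairs $(v,a)$ with $a\in L/L_v$, and the edges are the pairs $(e,a)$ with $a\in L/L_e$. The edge $(e,a)$ runs from $(o(e),a)$ to $(t(e),a+\ell_e)$, for elements $\ell_e\in L$ which vanish on $T$. The connectedness of $\Delta$ is equivalent to $L$ being generated by the $L_v$ and the $\ell_e$.

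Form $\Delta'$ by moving the terminus of $(e,a)$ to $(o(e),a+\ell_e)$ for each $e\notin T$. This graph is again connected, has rank $k$, and carries a faithful action of $L$. It has no vertex of valence one, by the condition on the stabilisers of edges of $T$. For $b\in L$, define an automorphism $\rho_b$ of $\Delta'$ as follows. It sends $(v,a)$ to $(v,b-a)$, sends $(e,a)$ to $(e,b-a)$ if $e\in T$, and sends $(e,a)$ to the reverse of $(e,b-a-\ell_e)$ if $e\notin T$. These maps extend the action of $L$ to an action of $D_m$ generated by $\rho_0$ and $\rho_1$. This action is faithful, since for $m\geq3$ every non-trivial normal subgroup of $D_m$ meets $L$ non-trivially. A finite group acting faithfully on a connected graph of rank at least two without vertices of valence one embeds in the outer automorphism group of the fundamental group. So we obtain $D_m\leq\out(F)$.

An involution of $\Delta'$ with a fixed point lifts to an involution of $\aut(F)$. The map $\rho_0$ fixes $(v,0)$. If $1\in2L+L_v$ for some $v$, then $\rho_1$ fixes a vertex. Otherwise $m$ is even and every $L_v$ lies in $2L$, so some $\ell_e$ is odd. Then $\rho_1$ fixes the midpoint of an edge $(e,a)$ with $2a=1-\ell_e$.
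\end{proof}

\section{Assembling the proof of Theorem~\ref{thm:main}}\label{sec:assemble}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $G$ is one-ended. Then $R$ lies in no proper free factor, and in particular is not primitive. The map $\theta$ is onto by Corollary~\ref{cor:onto}. If $\phi\in\aut(F;R)$ induces an inner automorphism of $G$, then its product with some inner automorphism of $F$ induces the identity, so $\phi$ is inner by Theorem~\ref{thm:inject}. This proves (\ref{main:iso}).

By (\ref{main:iso}) and Lemma~\ref{lem:dihedral}, a finite subgroup of $\out(G)$ is isomorphic to $C_m$ or $D_m$ for some $m$. It embeds in $\out(F)$ and contains an element of order $m$, so $m\in\mathcal{O}_k$. This proves (\ref{main:finite}).

Conversely, let $m\in\mathcal{O}_k$. By Proposition~\ref{prop:realise} and Lemma~\ref{lem:reflections}, each of $C_m$ and $D_m$ is isomorphic to $\out(F;R)$ for some $R$ lying in no proper free factor. For every $n>1$ the corresponding group $G$ is one-ended, by Proposition~\ref{prop:classical}(\ref{c:ends}), and $\out(G)\cong\out(F;R)$.

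Finally, part (\ref{main:ends}) follows from Corollary~\ref{cor:onto} and Proposition~\ref{prop:ends}.
\end{proof}

\section{Two applications}\label{sec:applications}

We finish with the two corollaries stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
The condition is clearly sufficient. Suppose that $\psi:G_1\to G_2$ is an isomorphism, where $G_i=F_i/\ncl{R_i^{n_i}}$. The largest order of a torsion element of $G_i$ is $n_i$, so $n_1=n_2=n$. The group $H_1(G_i;\Z/n)$ is a free $\Z/n$-module of the same rank as $F_i$, so $F_1$ and $F_2$ have equal rank. If both $R_i$ are primitive there is nothing more to prove, so by symmetry we may assume that $R_2$ is not. By Theorem~\ref{thm:nielsen}, $\psi$ lifts to an isomorphism $F_1\to F_2$, and this takes $\ncl{R_1^n}$ onto $\ncl{R_2^n}$. By Proposition~\ref{prop:classical}(\ref{c:magnus}) it sends $R_1$ to a conjugate of $R_2^{\pm1}$. Composing with an inner automorphism completes the proof.
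\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aut}]
The isomorphism follows from Corollary~\ref{cor:onto} and Theorem~\ref{thm:inject}. McCool's algorithm computes a finite presentation for the stabiliser in $\aut(F)$ of the cyclic word $R$, with generators given as explicit automorphisms \cite{McCool}. Whitehead's algorithm decides whether some automorphism sends $R$ to $R^{-1}$, and finds one if so. Any given element of the stabiliser can be written in McCool's generators by enumeration, so we obtain a finite presentation for $\aut(F;R)$. Adding the relator $\gamma_{R^n}$ gives a presentation for $\aut(G)$. Adding instead the relators $\gamma_{x_1},\ldots,\gamma_{x_k}$ gives one for $\out(G)$.
\end{proof}

\end{document}
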